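\documentclass[a4paper,11pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\OO{\mathcal{O}}
\newcommand\CH{\mathrm{CH}}
\newcommand\cl{\mathrm{cl}}
\newcommand\Pic{\mathrm{Pic}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Res{\mathrm{Res}}
\newcommand\Frob{\mathrm{Frob}}
\newcommand\ur{\mathrm{ur}}
\newcommand\dlog{\operatorname{dlog}}
\newcommand\Eproof{\hfill$\square$\medskip}

\title{Torsion zero-cycles with trivial cycle class\\ on surfaces over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In \cite{CTS}, Colliot-Th\'el\`ene and Scavia asked whether Jannsen's
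$p$-adic cycle map is injective on the $p$-primary torsion zero-cycles
of a smooth projective surface over a number field. We show that the
answer is negative for every number field and every prime $p$, and
that the kernel can be arbitrarily large. Over suitable number fields,
injectivity fails even for products of two elliptic curves and for K3
surfaces. The cycles are detected by a residue symbol at a
supersingular place. Their classes are killed by means of a
globalization theorem for the Galois cohomology of $p$-adic lattices.
\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

\subsection{Jannsen's cycle map}

Let $p$ be a prime and $X$ a smooth projective variety over a finitely
generated field $k$ of characteristic different from $p$. In
\cite{Ja}, Jannsen defined continuous \'etale cohomology and a cycle map
$$\cl : \CH^i(X) \longrightarrow H^{2i}_{\mathrm{cont}}(X,\Z_p(i)).$$
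It is conjecturally injective after tensoring with $\Q$. We are
concerned with its restriction to the $p$-primary torsion subgroup
$\CH^i(X)\{p\}$.

This restriction is injective for $i=1$ (\cite{Ja}), and for $i=2$ when
$k$ is finite, by work of Colliot-Th\'el\`ene, Sansuc and Soul\'e
(\cite{CTSS}). In characteristic zero one has the following result
(\cite{Sa}, see also \cite[\S 4]{CTS}).

\begin{thm}[Saito]\label{saito}
Let $k$ be finitely generated over $\Q$. Suppose that $X$ is
geometrically connected, has a zero-cycle of degree one, and satisfies
$H^1(X,\OO_X)=H^2(X,\OO_X)=0$. Then $\cl$ is injective on
$\CH^2(X)\{p\}$.
\end{thm}

Scavia and Suzuki showed in \cite{SS} that injectivity on torsion can
fail, for instance in codimension three on a fourfold over a number
field. Alexandrou and Schreieder (\cite{AS}) found counterexamples for
zero-cycles in dimension at least three, over suitable finitely
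generated fields. Colliot-Th\'el\`ene and Scavia (\cite{CTS}) reached
dimension two, with $p=2$. Their surfaces have no rational point and
are defined over a field of transcendence degree one over $\Q$.

\subsection{Surfaces over number fields}

The introduction of \cite{CTS} ends with three open questions. When $k$
is a \emph{number field}, is $\cl$ injective on $\CH^i(X)\{p\}$ if
\begin{enumerate}
\item[(a)] $X$ is a surface and $i=2$?
\item[(b)] $X$ is a threefold and $i=2$?
\item[(c)] $X$ is a threefold and $i=3$?
\end{enumerate}
A counterexample to (a) gives one to (b) and (c) by taking the product
with $\PP^1$. Our main result therefore answers all three.

\begin{thm}\label{mainA}
Let $k$ be a number field, $p$ a prime and $N\geq 1$. There is a smooth
projective geometrically connected curve $C$ over $k$, with a rational
point, such that the kernel of
$$\cl : \CH^2(C\times C)\longrightarrow H^4_{\mathrm{cont}}(C\times C,\Z_p(2))$$
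contains a subgroup isomorphic to $(\Z/p)^N$ which injects into
$\CH^2(C\times C)/p$.
\end{thm}

These cycles have trivial class in $H^4(C\times C,\mu_n^{\otimes 2})$
for every $n$. If the number field is allowed to grow, the surface can
be fixed in advance and taken to be very simple.

\begin{thm}\label{mainB}
Let $E$ and $E'$ be elliptic curves over a number field $k$. Suppose
that both have good supersingular reduction at a place $v$ above $p$
which is unramified over $\Q$. For every $N\geq 1$, there is a finite
extension $F/k$ such that, for $X=(E\times E')_F$, the kernel of $\cl$
on $\CH^2(X)$ contains a subgroup isomorphic to $(\Z/p)^N$ which injects
into $\CH^2(X)/p$. If $p$ is odd, the same holds for the Kummer K3
surface of $X$.
\end{thm}

By Elkies' theorem (\cite{El}), this applies to the square of any
elliptic curve over $\Q$, for infinitely many $p$. The K3 examples have
rational points. They show that the hypothesis $H^2(X,\OO_X)=0$ cannot
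be dropped from Theorem \ref{saito}. All our cycles are torsion, so the
conjecture with rational coefficients is not affected.

\subsection{The strategy}

We use exterior products
$$z(P,b)=([P]-[0])\times([b]-[0]), \qquad P\in E[p],\quad b\in E'.$$
Multiplying by a torsion point is a device of Schoen (\cite{Sc}), also
used in \cite{SS} and \cite{AS}. The class of $z(P,b)$ comes from a
cup-product in $H^2(F,M)$, where $M=T_pE\otimes T_pE'$. We have to make
this cup-product vanish while keeping the cycle nonzero.

We first do so over a $p$-adic field $L$. Failures of injectivity over
local fields go back to Parimala and Suresh (\cite{PS}). The closest
result to ours is due to Hiranouchi (\cite{Hi}), who showed with Hilbert
symbols that the cycle map \emph{modulo $p$} need not be injective on
the square of a supersingular curve. We need torsion cycles whose
\emph{integral} class vanishes, and we get them by restricting to a
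thickening of the special fibre and taking a residue. The
$\mathcal K_2$-cohomology of such thickenings was studied by Bloch and
Stienstra (\cite{Bl,St}); its use for zero-cycles over $p$-adic fields
was proposed by Kerz, Esnault and Wittenberg (\cite[\S 10]{KEW}).

Such a cycle descends to a number field $F\subset L$, but its class in
$H^2(F,M)$ need not vanish there. The main step is to kill this class by
enlarging $F$ \emph{inside} $L$, so that the cycle survives. For this we
prove that, when the Galois group of $L$ acts trivially on $M/p$ and on
$\mu_p$, the map
$$H^1(F',M)\longrightarrow H^1(L,M)$$
is surjective for some number field $F'$ with $F\subset F'\subset L$. The
proof makes a Selmer group small by twisting with a character of order
$p$, an idea of Mazur and Rubin (\cite{MR}). The character is built from
a relation between Frobenius elements, as in the theorem of Gras and
Munnier (\cite{GM}).

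Finally, a fibre product of conjugate covers of $\PP^1$ carries the
examples from $F$ down to the given field $k$.

\subsection{Organization of the paper}

Section 1 is about Galois cohomology and involves no geometry. It proves
the globalization theorem and its consequence for $H^2$. Section 2
constructs the residue symbol and the local cycles, and then proves
Theorems \ref{mainB} and \ref{mainA}.

\section{Galois cohomology of lattices}

\subsection{Notation}

Cohomology with $p$-adic coefficients is always continuous cohomology.
We write $G_F$ for the absolute Galois group of a field $F$. If $F$ is a
number field, a \emph{lattice} over $F$ is a free $\Z_p$-module of finite
rank with a continuous action of $G_F$, unramified at almost all places.
The localization of a class $x$ at a place $u$ is denoted by $x_u$.

Let $F$ be totally imaginary and let $S$ be a finite set of finite places
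containing those above $p$. Let $G_S$ be the Galois group of the maximal
extension unramified outside $S$. For a $G_S$-module $U$ of finite type
over $\Z_p$, put $U^*=\Hom(U,\mu_{p^\infty})$. We use two standard
results (\cite[\S\S 8.6--8.7]{NSW}, \cite[\S 1.7]{Ru}).

\paragraph{Poitou--Tate duality}
The images of $H^1(G_S,U)$ in $\bigoplus_{u\in S}H^1(F_u,U)$ and of
$H^1(G_S,U^*)$ in $\bigoplus_{u\in S}H^1(F_u,U^*)$ are exact annihilators
of each other under the sum of the local Tate pairings.

\paragraph{The Greenberg--Wiles formula}
Suppose that $\mu_p\subset F$, and identify $\mu_p$ with $\Z/p$. Choose
subspaces $\Lambda_u\subset H^1(F_u,\Z/p)$ for $u\in S$. Let $A$ and $B$
be the subspaces of $H^1(G_S,\Z/p)$ defined by the local conditions
$(\Lambda_u)$ and $(\Lambda_u^\perp)$. Then
\begin{equation}\label{GW}
\dim A-\dim B=\sum_{u\in S}(\dim\Lambda_u-1)-\tfrac12[F:\Q].
\end{equation}

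\subsection{Globalization of integral classes}

\subsubsection{Statement of the theorem}

\begin{thm}\label{glob}
Let $F$ be a number field, $v$ a place above $p$ and $M$ a lattice over
$F$. Suppose that $G_{F_v}$ acts trivially on $M/p$ and on $\mu_p$. Then
there is a finite extension $F'$ of $F$, contained in $F_v$, such that
$$H^1(F',M)\longrightarrow H^1(F_v,M)$$
is surjective.
\end{thm}

It is equivalent to find a finite extension $F'/F$ and a place $w$ above
$v$, with $F'_w=F_v$, at which localization is surjective.

\subsubsection{Preparation of the field}

Choose a negative integer $-d$ which is a square in $\Q_p$. The place $v$
splits completely in $F(M/p,\mu_p,\sqrt{-d})$. We may therefore assume
that $F$ is totally imaginary and that $G_F$ acts trivially on $M/p$ and
$\mu_p$. We identify $\mu_p$ with $\Z/p$.

Let $m$ be the rank of $M$. Fix a finite set $S_0$ of $s\geq2$ finite
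places, containing those above $p$ and those where $M$ is ramified. Put
$$r=ms+1,\qquad d_v=[F_v:\Q_p].$$
By weak approximation and Krasner's lemma, for every $n>r$ there is an
extension $F_1/F$ of degree $n$ such that $F_1\otimes F_v$ is the product
of $F_v^r$ and one field, while $F_1\otimes F_u$ is a field for the other
$u\in S_0$. The places of $F_1$ above $S_0$ form two sets: a set $V$ of
$r$ places with completion $F_v$, and a set $\Sigma$ of $s$ remaining
places.

We take $n$ so large that
\begin{equation}\label{large}
\tfrac12[F_1:\Q]>r(d_v+1),
\end{equation}
and we rename $F_1$ as $F$. Note that $r$ and $s$ do not depend on $n$.

\subsubsection{An auxiliary character}

Put $H=H^1(F,\Z/p)=\Hom(G_F,\Z/p)$ and $H_u=H^1(F_u,\Z/p)$. For $u\nmid p$,
the unramified line $H_u^{\ur}$ is its own annihilator. Among the classes
of $H$ unramified outside $\Sigma\cup V$, let
$$A=\{a : a_u=0 \text{ for all } u\in V\},\qquad
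B=\{b : b_u=0 \text{ for all } u\in\Sigma\}.$$
We have $\dim H_u=2+[F_u:\Q_p]$ if $u\mid p$, and $\dim H_u=2$ for the other
finite places. The local degrees of the places of $\Sigma$ above $p$ add
up to $[F:\Q]-rd_v$. So \eqref{GW} and \eqref{large} give
\begin{equation}\label{AB}
\dim A-\dim B=s+[F:\Q]-rd_v-r-\tfrac12[F:\Q]>0.
\end{equation}

\begin{lem}\label{char}
There are a finite set $Q$ of finite places, disjoint from $\Sigma\cup V$,
and a character $\theta\in H$ with the following properties, where
$S=\Sigma\cup V\cup Q$.
\begin{enumerate}
\item The character $\theta$ is unramified outside $S$, trivial at the
places of $V$, and ramified at every place of $Q$.
\item If $\chi\in H^1(G_S,\Z/p)$ is trivial at the places of $\Sigma$, then
it is unramified at the places of $Q$.
\item If such a $\chi$ is also trivial at the places of $Q$, then $\chi=0$.
\end{enumerate}
\end{lem}
\emph{Proof:} Let $h=\dim B$. There is a linear map
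$$f=(f_0,\dots,f_h):A+B\longrightarrow\F_p^{h+1}$$
which is surjective on $A$ and maps $B$ isomorphically onto the hyperplane
of vectors with sum zero. Indeed, define $f$ on $B$ first, and write
$A=(A\cap B)\oplus A'$. By \eqref{AB}, $\dim A'\geq h+1-\dim(A\cap B)$, so we
can map $A'$ onto a complement of $f(A\cap B)$.

By Chebotarev's theorem, there are distinct places $q_0,\dots,q_h$ outside
$\Sigma\cup V$ such that $x(\Frob_{q_j})=f_j(x)$ for all $x\in A+B$. Let $Q$ be
the set of these places. Then
$$A\longrightarrow\bigoplus_{q\in Q}H_q^{\ur}\ \text{ is surjective},\qquad
B\longrightarrow\bigoplus_{q\in Q}H_q^{\ur}\ \text{ is injective}.$$

By Poitou--Tate duality, the image of $H^1(G_S,\Z/p)$ in
$$\bigoplus_{u\in V}H_u\ \oplus\ \bigoplus_{q\in Q}H_q/H_q^{\ur}$$
is the annihilator of $B$. The space $H_q/H_q^{\ur}$ is dual to $H_q^{\ur}$.
Consider the element whose components are $0$ at $V$ and evaluation at
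$\Frob_q$ at each $q\in Q$. It annihilates $B$, because $\sum_j f_j=0$ on $B$.
Any preimage $\theta$ satisfies Point 1.

Let $\chi$ be as in Point 2. For $a\in A$, the sum of the local pairings
$\langle\chi_u,a_u\rangle$ over $S$ is zero, and only the places of $Q$
contribute to it. Since $A$ surjects onto $\bigoplus_Q H_q^{\ur}$, each
$\chi_q$ annihilates $H_q^{\ur}$ and is therefore unramified. This proves
Point 2 and shows that $\chi\in B$. Point 3 follows from the injectivity
above. \Eproof

\subsubsection{Proof of Theorem \ref{glob}}

Let $O=\Z_p[\zeta_p]$, with uniformizer $\lambda=\zeta_p-1$. Let $M_\theta$ be
$M\otimes_{\Z_p}O$ with the Galois action twisted by $\zeta_p^{\,\theta}$, and
let $W=M_\theta^*$. Then $W$ is a divisible $O$-module, and $W[\lambda]$ is the
trivial Galois module $(\Z/p)^m$. Put
$$\mathcal S=\{x\in H^1(G_S,W) : x_u=0\text{ for all }u\in\Sigma\cup Q\}.$$

\begin{lem}\label{selmer}
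We have $\dim_{\F_p}\mathcal S[\lambda]\leq ms$.
\end{lem}
\emph{Proof:} Consider the exact sequence
$$0\longrightarrow W[\lambda]\longrightarrow W\overset{\lambda}{\longrightarrow}W\longrightarrow0.$$
The preimage $\mathcal T$ of $\mathcal S$ in $H^1(G_S,W[\lambda])$ surjects onto
$\mathcal S[\lambda]$. For $x\in\mathcal T$ and $u\in\Sigma\cup Q$, the class $x_u$
lies in the image of the connecting map
$$\partial_u:H^0(F_u,W)/\lambda\longrightarrow H^1(F_u,W[\lambda]).$$
This image has dimension at most $m$. It is thus enough to show that an
element $x\in\mathcal T$ which vanishes at the $s$ places of $\Sigma$ is zero.

By Point 2 of Lemma \ref{char}, applied to its $m$ coordinates, such an $x$
is unramified at each $q\in Q$. Choose $\sigma$ in the inertia group at $q$
with $\theta(\sigma)\neq0$. Since $M$ and $\mu_{p^\infty}$ are unramified at $q$,
the operator $\sigma-1$ acts on $W$ as $\varepsilon\lambda$ for some
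$\varepsilon\in O^\times$. Hence $H^0(F_q,W)=W[\lambda]$, and
$$\partial_q(y)(\sigma)=\varepsilon y\qquad\text{for } y\in W[\lambda].$$
So the only unramified class in the image of $\partial_q$ is zero, and
$x_q=0$. Point 3 of Lemma \ref{char} now gives $x=0$. \Eproof

Let $\Gamma$ be the cokernel of
$$H^1(G_S,M_\theta)\longrightarrow\bigoplus_{u\in V}H^1(F_u,M_\theta).$$
By Poitou--Tate duality, its Pontryagin dual is the image of $\mathcal S$ in
$\bigoplus_{V}H^1(F_u,W)$. Hence $\Gamma$ is an $O$-submodule of the Pontryagin
dual of $\mathcal S$. That dual is generated by $ms$ elements, by Lemma
\ref{selmer} and Nakayama's lemma. As $O$ is a discrete valuation ring, so
is $\Gamma$.

On the other hand, $\Gamma$ surjects onto $\bigoplus_{u\in V}\Gamma_u$, where
$\Gamma_u$ is the cokernel of localization at the single place $u$. There are
$r>ms$ summands, so $\Gamma_u=0$ for some $u\in V$.

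Let $F'/F$ be the cyclic extension cut out by $\theta$. The place $u$ splits
in $F'$; let $w$ be a place above it. The surjection
$H^1(F,M_\theta)\to H^1(F_u,M_\theta)$ factors through $H^1(F',M_\theta)$, and
$M_\theta\simeq M^{p-1}$ as a $G_{F'}$-module. Therefore
$H^1(F',M)\to H^1(F'_w,M)$ is surjective. \Eproof

\subsection{Capitulation in degree two}

\begin{cor}\label{capit}
Under the hypotheses of Theorem \ref{glob}, let $x\in H^2(F,M)$ satisfy $px=0$
and $x_v=0$. Then $x$ vanishes over a finite extension of $F$ contained in
$F_v$.
\end{cor}
\emph{Proof:} After enlarging $F$ inside $F_v$, we may assume that $G_F$ acts
trivially on $M/p$ and that $H^1(F,M)\to H^1(F_v,M)$ is surjective. Let
$\partial$ be the connecting map of $0\to M\to M\to M/p\to0$. Since $px=0$, we
have $x=\partial c$ with $c\in H^1(F,M/p)$. Since $x_v=0$, the class $c_v$ lifts
to $H^1(F_v,M)$. So there is $y\in H^1(F,M)$ whose reduction $\bar y$ satisfies
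$\bar y_v=c_v$.

The homomorphism $c-\bar y:G_F\to M/p$ is trivial on $G_{F_v}$. The extension
which it cuts out is therefore contained in $F_v$. Over this extension,
$c=\bar y$ and $x=\partial\bar y=0$. \Eproof

\section{Zero-cycles}

\subsection{Notation and exterior products}

For a connected scheme $Z$, let $SK_0(Z)$ be the kernel of rank and
determinant on $K_0(Z)$.

Let $E$ and $E'$ be elliptic curves over a field $F$ of characteristic zero.
Put $X=E\times E'$ and $M=T_pE\otimes T_pE'$. For $P\in E(F)$ and $b\in E'(F)$,
put
$$z(P,b)=([P]-[0])\times([b]-[0])\in\CH^2(X).$$
This class is additive in $P$ and in $b$. In particular it is killed by $p$
if $P$ is. The following description of its cycle class is standard.

\begin{lem}\label{class}
There are homomorphisms $\delta:E(F)\to H^1(F,T_pE)$ and
$\delta:E'(F)\to H^1(F,T_pE')$, compatible with extensions of $F$, such that
$\cl(z(P,b))=0$ whenever $\delta P\cup\delta b=0$ in $H^2(F,M)$.
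\end{lem}
\emph{Proof:} The cohomology of $E_{\bar F}$ relative to the origin, with
coefficients in $\Z_p(1)$, is $0$, $T_pE$ and $\Z_p$ in degrees $0$, $1$ and $2$.
Truncation gives a morphism
$$\iota:T_pE[-1]\longrightarrow R\Gamma(E_{\bar F},\Z_p(1))$$
in the derived category of $p$-adic $G_F$-modules. It identifies
$H^1(F,T_pE)$ with the group of classes in $H^2(E,\Z_p(1))$ which vanish on the
origin and on $E_{\bar F}$. The class of $[P]-[0]$ is one of them, and this
defines $\delta P$.

The product of $\iota$ with its analogue for $E'$ is a morphism
$M[-2]\to R\Gamma(X_{\bar F},\Z_p(2))$. The cycle map is compatible with
pull-backs and products (\cite[\S 3]{Ja}). So $\cl(z(P,b))$ is, up to sign, the
image of $\delta P\cup\delta b$ under the induced map
$H^2(F,M)\to H^4(X,\Z_p(2))$. \Eproof

\subsection{Supersingular elliptic curves}

Let $K$ be a finite extension of $\Q_p$, with uniformizer $\pi$, residue field
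$\kappa$ and absolute ramification index $e$. Let $E/K$ have good supersingular
reduction $\bar E$, and suppose that $E[p]\subset E(K)$.

The \emph{level} of a nonzero point of the formal group is the largest $i$ such
that the point is zero modulo $\pi^i$. All the $p$-torsion points lie in the
formal group. We write $i(E)$ for the smallest of their levels.

\begin{dfn}
A pair $(E,E')$ of elliptic curves over $K$ is \emph{admissible} if both have
good supersingular reduction and $K$-rational $p$-torsion, if $i(E)\leq i(E')$,
and if $i(E)$ is prime to $p$.
\end{dfn}

Admissibility is preserved by extensions of $K$ with ramification index prime
to $p$.

\begin{lem}\label{const}
Let $1\leq i\leq i(E)$. Then $\OO_K/\pi^{2i}=\kappa[t]/t^{2i}$, where $t$ is the
image of $\pi$. Over this ring, the smooth model of $E$ is the constant
deformation of $\bar E$.
\end{lem}
\emph{Proof:} Let $T$ be a parameter of the formal group. By Weierstrass
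preparation, $[p](T)$ is a unit times $\prod_{P\in E[p]}(T-T(P))$. So the
coefficient of $T^j$ has valuation at least $(p^2-j)i$.

For $j=1$ this gives $e\geq2i$, whence the first assertion. For $j=p$ it shows
that the Hasse invariant vanishes modulo $\pi^{2i}$. By Igusa's theorem
(\cite[12.4.3]{KM}), a deformation of $\bar E$ over an artinian local
$\kappa$-algebra with zero Hasse invariant is constant. \Eproof

\begin{lem}\label{exist}
Let $K'$ be a finite extension of $\Q_p$.
\begin{enumerate}
\item If $K'/\Q_p$ is unramified, any two elliptic curves over $K'$ with good
supersingular reduction form an admissible pair over a finite extension.
\item In general, there are a finite extension $K/K'$ and an elliptic curve $E$,
defined over a number field contained in $K$, such that $(E,E)$ is admissible
over $K$.
\end{enumerate}
\end{lem}
\emph{Proof:} In Point 1, the Weierstrass polynomial of $[p](T)/T$ is Eisenstein
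of degree $p^2-1$ for both curves. Thus $K=K'(E[p],E'[p])$ is tamely ramified over
$\Q_p$, and $i(E)=i(E')=e/(p^2-1)$ is prime to $p$.

For Point 2, choose $K\supset K'$ such that $c=e/(p-1)-p$ is an integer at least
$2$, and choose a supersingular curve $\bar E$ over $\kappa$. Let $\mathcal A$ be the
ring classifying deformations of $\bar E$ with a Drinfeld basis $(P_1,P_2)$ of the
$p$-torsion. It is regular of dimension two, with regular parameters $x=T(P_1)$
and $y=T(P_2)$ (\cite[Theorem 5.1.1 and \S 5.3]{KM}). In $\mathcal A$, the element
$p$ is a unit times the product of the $T(aP_1+bP_2)$, for $0\leq a,b<p$ not both
zero. Hence $\mathcal A$ is a quotient of $W(\kappa)[[x,y]]/(p-g)$, where
$$g=(\text{unit})\cdot y^{p-1}\prod_{a\neq0,\ b}g_{ab},\qquad
g_{ab}\equiv ax \bmod (x^2,y).$$
Both rings are regular of dimension two, so they are equal.

Substitute $x=\pi$ and $y=\pi^cy'$. Since $(p-1)c+p^2-p=e$, the equation $p=g$
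becomes
$$y'^{\,p-1}U(y')=p/\pi^e,$$
where $U$ is a convergent power series over $\OO_K$, congruent modulo $\pi$ to a
nonzero constant. By Hensel's lemma, it has a solution after an unramified
extension of $K$. We obtain a curve $E/K$ with $E[p]\subset E(K)$ and $i(E)=1$.

In characteristic zero the $p$-torsion is finite \'etale over the space of
Weierstrass equations. By the implicit function theorem, these properties of $E$
persist under a small change of its coefficients. We may thus take the
coefficients to be algebraic numbers. \Eproof

\subsection{A residue symbol}

In this paragraph, $Y=\bar E\times\bar E'$ is a product of two supersingular
elliptic curves over $\kappa$. Let $\mathcal B\subset\mathcal Z\subset\Omega^1_Y$ be the
Zariski sheaves of exact and closed forms.

\subsubsection{The target}

\begin{lem}\label{inj}
The map $d:H^2(Y,\OO_Y)\to H^2(Y,\mathcal Z)$ is injective.
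\end{lem}
\emph{Proof:} Let $\varphi$ be the absolute Frobenius. We have the exact sequences
of $\OO_Y$-modules
$$0\to\OO_Y\to\varphi_*\OO_Y\overset{d}{\to}\varphi_*\mathcal B\to0,\qquad
0\to\varphi_*\mathcal B\to\varphi_*\mathcal Z\to\Omega^1_Y\to0,$$
the second one given by the Cartier operator. By supersingularity, $\varphi$ acts
as zero on $H^1(Y,\OO_Y)$, hence also on
$H^2(Y,\OO_Y)=H^1(\bar E,\OO)\otimes H^1(\bar E',\OO)$. So
$H^2(Y,\OO_Y)\to H^2(Y,\mathcal B)$ is injective.

It remains to show that the connecting map
$\partial:H^1(Y,\Omega^1_Y)\to H^2(Y,\mathcal B)$ is zero. Its source is generated by
products $x\cup\omega$, where $x\in H^1(Y,\OO_Y)$ and $\omega$ is a regular form pulled
back from one of the two curves. On a curve, $d:H^1(\OO)\to H^1(\mathcal B)$ is
surjective. Therefore $\partial\omega=dy$ for some $y\in H^1(Y,\OO_Y)$. By
$\OO_Y$-linearity of the two sequences,
$$\partial(x\cup\omega)=\pm\,d(\varphi(x)\cup y)=0.$$
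\Eproof

\subsubsection{Construction}

Let $R=\kappa[t]/t^n$ and $Y_R=Y\otimes_\kappa R$. Let $j$ be a multiple of $p$ with
$0<j<n$. A local section of $\Omega^2_{Y_R/\kappa}$ can be written as
$$\eta=\sum_{a\geq0}t^a\eta_a+\sum_{a\geq1}t^{a-1}dt\wedge\omega_a,\qquad
\eta_a\in\Omega^2_Y,\quad\omega_a\in\Omega^1_Y,$$
and the coefficients with $a<n$ are unique. Put $\Res_j(\eta)=\omega_j$. If $\eta$ is
closed, then $d\omega_j=j\eta_j=0$.

Let $\mathcal K_2$ be the sheaf of Quillen's $K_2$ on $Y_R$. The map
$\dlog:\mathcal K_2\to\Omega^2_{Y_R/\kappa}$ sends $\{f,g\}$ to $\dlog f\wedge\dlog g$. Its
image consists of closed forms: $K_2$ of a local ring is generated by
Dennis--Stein symbols $\langle a,b\rangle$, whose images are
$\pm\,da\wedge db/(1-ab)$. We thus get a morphism of abelian sheaves
$\Res_j\circ\dlog:\mathcal K_2\to\mathcal Z$.

Vector bundles on any $\kappa$-scheme have Chern classes
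$c_i\in H^i(-,\mathcal K_i)$, obtained by pulling back Gillet's universal classes
(\cite{Gi}). They satisfy the Whitney formula, and $c_1$ is the determinant. So
$c_2$ is additive on $SK_0$, and we obtain a homomorphism
$$\rho_j=\Res_j\circ\dlog\circ\,c_2:SK_0(Y_R)\longrightarrow H^2(Y,\mathcal Z).$$
Its target is killed by $p$.

\subsubsection{The leading term}

\begin{prop}\label{formula}
Let $\mathcal L$ and $\mathcal L'$ be line bundles on $Y_R$ given by \v Cech cocycles
$$f\equiv1+t^i\alpha \bmod t^{i+1},\qquad g\equiv1+t^m\beta \bmod t^{m+1},$$
where $1\leq i,m<n$ and $\alpha$, $\beta$ are $1$-cocycles of $\OO_Y$. Then
$$\rho_j\big(([\mathcal L]-1)([\mathcal L']-1)\big)=
\begin{cases}0&\text{if } i+m>j,\\ \pm\,i\,d(\alpha\cup\beta)&\text{if } i+m=j.\end{cases}$$
\end{prop}
\emph{Proof:} By the Whitney formula, the element lies in $SK_0(Y_R)$ and its second
Chern class is $-c_1(\mathcal L)\cup c_1(\mathcal L')$. Up to sign, this class is
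represented by the cocycle $\{f_{ab},g_{bc}\}$. Omit the indices, and give weight one
to $t$ and $dt$. Up to terms of higher weight,
$$\dlog f=t^i\,d\alpha+i\,t^{i-1}\alpha\,dt,\qquad
\dlog g=t^m\,d\beta+m\,t^{m-1}\beta\,dt.$$
So $\dlog f\wedge\dlog g$ has weight at least $i+m$, which gives the first case. Its
term of weight $i+m$ containing $dt$ is
$$t^{i+m-1}dt\wedge(i\,\alpha\,d\beta-m\,\beta\,d\alpha).$$
If $i+m=j$, then $m\equiv-i \bmod p$, and the last factor is $i\,d(\alpha\beta)$.
\Eproof

\subsection{Cycles over a $p$-adic field}

\begin{prop}\label{local}
Let $(E,E')$ be admissible over $K$, and let $N\geq1$. There are a finite extension
$L/K$, a point $P\in E(L)[p]$ and points $b_1,\dots,b_N\in E'(L)$ such that
\begin{enumerate}
\item the $z(P,b_a)$ are linearly independent in $\CH^2(X_L)/p$;
\item $\delta P\cup\delta b_a=0$ in $H^2(L,M)$ for every $a$.
\end{enumerate}
\end{prop}
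\emph{Proof:} Let $Y=\bar E\times\bar E'$. The groups $\Pic(Y)$ and $\CH_0(Y)$ are
finitely generated, the latter by \cite{KS}. Hence $c=\dim K_0(Y)/p$ is finite.

Let $L/K$ be totally ramified, of large degree prime to $p$. Neither $Y$ nor $c$
depends on $L$, whereas $i=i(E_L)$ is prime to $p$ and as large as we wish. Let
$\mathcal X$ be the abelian scheme over $\OO_L$ extending $X_L$. By Lemma \ref{const},
its reduction modulo the $2i$-th power of the maximal ideal is $Y_R$, with
$R=\kappa[t]/t^{2i}$.

Choose $P\in E(L)[p]$ of level $i$. For each $m$ in
$$I=\{m : 1\leq m<i,\ p\mid i+m\},$$
choose a point $b^{(m)}\in E'(L)$ of level $m$. Let $\mathcal L$ and $\mathcal L_m$ be the
pull-backs to $\mathcal X$ of the line bundles $\OO([P]-[0])$ and $\OO([b^{(m)}]-[0])$
on the two factors, and put
$$\xi_m=([\mathcal L]-1)([\mathcal L_m]-1)\in SK_0(\mathcal X).$$

By Abel's theorem, $\OO([P]-[0])$ is trivial modulo $t^i$ but not modulo $t^{i+1}$.
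So on $Y_R$ the bundle $\mathcal L$ has a cocycle $1+t^i\alpha+\cdots$, where $\alpha$
comes from a nonzero class in $H^1(\bar E,\OO)$. Likewise $\mathcal L_m$ has a cocycle
$1+t^m\beta_m+\cdots$, where $\beta_m$ comes from a nonzero class in
$H^1(\bar E',\OO)$. The K\"unneth formula gives $\alpha\cup\beta_m\neq0$. By Proposition
\ref{formula} and Lemma \ref{inj},
$$\rho_{i+m}(\xi_m)\neq0,\qquad\rho_{i+m}(\xi_{m'})=0\quad\text{for } m'>m.$$
Therefore the $\xi_m$ are linearly independent in $SK_0(\mathcal X)/p$.

We now pass to the generic fibre. Since $\Pic(\mathcal X)=\Pic(X_L)$, the localization
sequence gives an exact sequence
$$K_0(Y)\longrightarrow SK_0(\mathcal X)\longrightarrow SK_0(X_L)\longrightarrow0.$$
So the $\xi_m$ span a subspace of $SK_0(X_L)/p$ of dimension at least $|I|-c$. The
natural map $\CH^2(X_L)\to SK_0(X_L)$ sends $z(P,b^{(m)})$ to the restriction of
$\xi_m$. Hence the linear map
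$$E'(L)/p\longrightarrow\CH^2(X_L)/p,\qquad b\longmapsto z(P,b),$$
has rank at least $|I|-c$.

Since $pP=0$, we also have a linear map
$$E'(L)/p\longrightarrow H^2(L,M)[p],\qquad b\longmapsto\delta P\cup\delta b.$$
The $\Z_p$-module $H^2(L,M)$ is finitely generated, and $H^2(L,M)/p$ embeds into
$H^2(L,M/p)$, which has dimension at most $4$ by local duality. So
$\dim H^2(L,M)[p]\leq4$. On the kernel of the second map, the first one thus has rank
at least $|I|-c-4$. This is at least $N$ when $i$ is large enough. \Eproof

\subsection{Cycles over a number field}

\subsubsection{Products of elliptic curves}

\begin{thm}\label{product}
Let $E$ and $E'$ be elliptic curves over a number field $k$. Suppose that $k$ embeds
into a finite extension $K$ of $\Q_p$ over which $(E,E')$ is admissible, and let
$N\geq1$. There are a finite extension $F/k$, a point $P\in E(F)[p]$ and points
$b_1,\dots,b_N\in E'(F)$ such that the cycles $z(P,b_a)$ have trivial class in
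$H^4(X_F,\Z_p(2))$ and are linearly independent in $\CH^2(X_F)/p$. Moreover, $F$ can be
chosen so that $E(F)$ is infinite.
\end{thm}
\emph{Proof:} Take $L$, $P$ and the $b_a$ as in Proposition \ref{local}. Let $L^{a}$ be
the field of algebraic numbers in $L$. The torsion point $P$ is defined over $L^{a}$.
The group $E'(L^{a})$ is dense in $E'(L)$, and $pE'(L)$ is open. As only the classes of
the $b_a$ modulo $p$ matter, we may assume that they lie in $E'(L^{a})$. Similarly
$E(L^{a})$ contains a point of infinite order, since the torsion of $E(L)$ is finite.

Choose a number field $F$ with $k\subset F\subset L$, dense in $L$, over which all these
points are defined. Then $L=F_v$ for a place $v$ above $p$. The group $G_L$ acts
trivially on $M/p=E[p]\otimes E'[p]$, and on $\mu_p$ by the Weil pairing. The classes
$\delta P\cup\delta b_a\in H^2(F,M)$ are killed by $p$ and vanish at $v$. By Corollary
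\ref{capit}, they all vanish after a finite extension of $F$ inside $L$.

Lemma \ref{class} then gives $\cl(z(P,b_a))=0$. The cycles are independent modulo $p$
over $F$ because they are so over $L$. \Eproof

\subsubsection{Proof of Theorem \ref{mainB}}

The assertion about $X=(E\times E')_F$ follows from Theorem \ref{product} and Point 1 of
Lemma \ref{exist}, since the cycles $z_a=z(P,b_a)$ are killed by $p$.

Suppose that $p$ is odd. Let $\sigma:\widetilde X\to X$ be the blow-up of the
$2$-torsion, and let $q:\widetilde X\to Z$ be the double cover of the Kummer surface.
The involution $-1$ changes the sign of both factors of $z_a$, so it fixes $z_a$. The
$p$-torsion cycles $z_a'=q_*\sigma^*z_a$ therefore satisfy
$$q^*z_a'=2\sigma^*z_a.$$
Since $\sigma_*\sigma^*$ is the identity, they are independent modulo $p$. Moreover
$q^*\cl(z_a')=0$. The map $q^*$ is injective on $H^4(Z,\Z_p(2))$, because its composite
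with the trace is multiplication by $2$. So $\cl(z'_a)=0$. \Eproof

\subsubsection{Proof of Theorem \ref{mainA}}

Apply Point 2 of Lemma \ref{exist} to a completion of $k$ above $p$, and then Theorem
\ref{product}. We get a finite extension $F/k$, of degree $n$ say, an elliptic curve
$E/F$ with $E(F)$ infinite, and $p$-torsion cycles
$$z_a=D\times D_a\in\CH^2(E\times E),\qquad D,D_a\in\Pic^0(E),\quad1\leq a\leq N,$$
which have trivial class and are independent modulo $p$. Let $\ell\in\{2,3\}$ be
different from $p$. Below, $\sigma$ and $\tau$ denote $k$-embeddings of $F$ into
$\bar k$.

\begin{lem}\label{curve}
There are a smooth projective geometrically connected curve $C/k$ with a rational
point, and a morphism $\psi:C_F\to E$ of degree $\ell^{n-1}$, such that
$(\psi^\tau)_*(\psi^\sigma)^*$ is zero on $\Pic^0(E^\sigma)$ whenever $\sigma\neq\tau$.
\end{lem}
\emph{Proof:} Choose $g:E\to\PP^1_F$ of degree $\ell$. Since $E(F)$ is infinite, we can
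choose the coordinate on $\PP^1_F$ so that $0$ and $\infty$ are not branch points and
$0$ is the image of an $F$-point. The image of $F$ in $\prod_\sigma\bar k$ is Zariski
dense. After multiplying $g$ by a suitable element of $F^\times$, we may thus assume
that the conjugates $g^\sigma$ have pairwise disjoint branch loci.

Let $\mathrm R_{F/k}$ denote Weil restriction, and put
$$C=\mathrm R_{F/k}(E)\times_{\mathrm R_{F/k}(\PP^1_F)}\PP^1_k.$$
This curve has a $k$-point above $0$. Over $\bar k$ it is the fibre product of the $n$
covers $g^\sigma$. It is smooth, because at most one of them is ramified above any given
point. It is connected, because their Galois closures are linearly disjoint: a common
subcover of one of these closures and of the compositum of the others is unramified
over $\PP^1_{\bar k}$, hence trivial.

Let $\psi:C_F\to E$ be the natural projection. For $\sigma\neq\tau$, the pair
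$(\psi^\sigma,\psi^\tau)$ maps $C_{\bar k}$ onto $E^\sigma\times_{\PP^1}E^\tau$ with degree
$\ell^{n-2}$. Hence
$$(\psi^\tau)_*(\psi^\sigma)^*=\ell^{n-2}(g^\tau)^*(g^\sigma)_*,$$
which is zero on $\Pic^0$ since $\Pic^0(\PP^1)=0$. \Eproof

Let $\nu:(C\times C)_F\to C\times C$ be the natural finite \'etale map, and put
$$y_a=\nu_*(\psi\times\psi)^*z_a\in\CH^2(C\times C).$$
These cycles are killed by $p$. They have trivial class, because $\cl$ commutes with
pull-backs and with finite \'etale push-forwards.

To see that they are independent, write $F\otimes_kF=F\times\prod_jF_j$, where the first
factor is the diagonal one. The cycle $(\psi\times\psi)_*\nu^*y_a$ is a sum of one term
for each factor. The diagonal term is $\ell^{2n-2}z_a$. The term for $F_j$ is the norm
from $F_j$ to $F$ of an exterior product of two classes in $\Pic(E_{F_j})$. Over $\bar k$,
the first of these classes becomes $(\psi^\tau)_*(\psi^\sigma)^*D^\sigma$ for some
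$\sigma\neq\tau$, which is zero by Lemma \ref{curve}. Since the Picard group of an
elliptic curve injects into its geometric Picard group, this term vanishes. Therefore
$$(\psi\times\psi)_*\nu^*y_a=\ell^{2n-2}z_a.$$
As $\ell\neq p$, the $y_a$ are linearly independent in $\CH^2(C\times C)/p$. They generate
the required subgroup $(\Z/p)^N$. \Eproof

\paragraph{Remark}
Pull the $y_a$ back to $C\times C\times\PP^{d-2}$ and multiply them by powers of the
hyperplane class. By the projective bundle formula, this gives counterexamples in every
dimension $d\geq2$ and every codimension $2\leq i\leq d$, over every number field and for
every $p$. The case $d=3$ answers questions (b) and (c) of the introduction.

\end{document}
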